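\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\grad}{grad}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathsf N}
\newcommand{\db}{\bar\partial}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\tR}{\widetilde R}
\numberwithin{equation}{section}

\begin{document}
\title{Eigenvalues on complex projective spaces and on pinched spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
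Consider a compact K\"ahler manifold, of any dimension, whose bisectional curvature is at least that of the Fubini--Study metric. We prove that each of its Laplace eigenvalues is at least the eigenvalue of complex projective space with the same index. A single equality at a positive index characterizes the Fubini--Study metric. Complex dimension one is the theorem of Lin, Wang and Xu on two-spheres.

We also compare with the round sphere in higher dimensions, under the assumption that the sectional curvature is at least one. The comparison holds at every index for regular Sasakian manifolds. For arbitrary metrics it holds up to any prescribed index once the curvature is sufficiently pinched.
\end{abstract}
\subjclass[2020]{Primary 58J50; Secondary 53C55, 53C21, 53C25}
\maketitle
\tableofcontents

\section{Introduction}

All manifolds are connected and have no boundary.

\begin{notation}[Spectral conventions]
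The eigenvalues $\lambda_0(A)\leq\lambda_1(A)\leq\cdots$ of a self-adjoint operator $A$ are repeated according to multiplicity, and $\mathcal N_A(\Lambda)$ is the number of those that are at most $\Lambda$. We put $\lambda_i(M,g):=\lambda_i(-\Delta_g)$. The unit sphere is $\Sp^n$, and $g_{\FS}$ is the Fubini--Study metric on $\CP^n$ with holomorphic sectional curvature $1$. Thus $(\CP^1,g_{\FS})=\Sp^2$, and
\[
\lambda_i(\CP^n,g_{\FS})=k(k+n)\qquad\text{for }\ \tbinom{n+k-1}{n}^2\leq i<\tbinom{n+k}{n}^2 .
\]
\end{notation}

In connection with Yau's problem on harmonic functions of polynomial growth, Colding and Minicozzi \cite{CM} recorded the question whether $\Ric\geq n-1$ on a closed $n$-manifold implies $\lambda_i(M,g)\geq\lambda_i(\Sp^n)$ for all $i$; see also Milman \cite{Milman}. The case of surfaces was settled in \cite[Theorem~1.8]{LWX}.

\begin{theorem}[Lin--Wang--Xu]\label{thm:LWX}
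A smooth metric on $S^2$ with $K_g\geq1$ has $\lambda_i(S^2,g)\geq\lambda_i(\Sp^2)$ for all $i\geq1$. If one of these inequalities is an equality, $g$ is the unit round metric.
\end{theorem}

Aryan, Han and Zhu \cite{AHZ} then obtained this from a contraction that preserves normalized volume. In higher dimensions the comparison is known for rotationally symmetric metrics \cite{LWX} and for strictly convex hypersurfaces of $\Sp^{n+1}$ \cite{AHZ}. Under a Ricci bound alone it fails in every dimension $n\geq3$ \cite{Donnelly,Aryan,LWX}. An extension of Theorem~\ref{thm:LWX} must therefore read the condition $K_g\geq1$ differently: as a bound on bisectional curvature, or as a bound on sectional curvature.

For a K\"ahler manifold $(M,g,J)$, the first reading is
\begin{equation}\label{eq:BK}
R(X,JX,JY,Y)\geq\tfrac12\bigl(1+g(X,Y)^2+g(JX,Y)^2\bigr)\qquad\text{for all unit }X,Y .
\end{equation}
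The right side is the bisectional curvature of $g_{\FS}$. Up to normalization, this is the hypothesis of the comparison theorems of Li and Wang \cite{LiWang}.

\begin{question}\label{q:main}
(a) Does \eqref{eq:BK} imply $\lambda_i(M,g)\geq\lambda_i(\CP^n,g_{\FS})$ for all $i$?

(b) Does $\sec_g\geq1$ imply $\lambda_i(M,g)\geq\lambda_i(\Sp^n)$ for all $i$?
\end{question}

Our main result answers (a) completely.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a compact K\"ahler manifold of complex dimension $n\geq1$ satisfying \eqref{eq:BK}. Then
\[
\lambda_i(M,g)\geq\lambda_i(\CP^n,g_{\FS}),\qquad i\geq1 .
\]
If equality holds for some $i\geq1$, then $(M,g)$ is holomorphically isometric to $(\CP^n,g_{\FS})$.
\end{theorem}

For $n=1$ this is Theorem~\ref{thm:LWX}. For $n\geq2$, the earlier sharp lower bounds that we know concern the first positive eigenvalue and its multiplicity; see \cite{CWZ,HWang} and the references there. In terms of counting functions, Theorem~\ref{thm:main} says the following.

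\begin{cor}
Under \eqref{eq:BK}, $\mathcal N_{-\Delta_g}(k(k+n))\leq\binom{n+k}{n}^2$ for every $k\geq1$. Unless $g$ is the Fubini--Study metric, the bound improves to $\binom{n+k-1}{n}^2$.
\end{cor}

\begin{remark}
For $n\geq2$, neither of the two usual weakenings of \eqref{eq:BK} suffices. Give $\CP^{n-1}\times\CP^1$ the product K\"ahler--Einstein metric with the Einstein constant of $g_{\FS}$. Both factors have first eigenvalue $n+1$, with multiplicities $n^2-1$ and $3$. So the product has at least $4n^2>(n+1)^2$ eigenvalues that are at most $2(n+1)$, whereas $\lambda_{(n+1)^2}(\CP^n,g_{\FS})=2(n+2)$. A bound on holomorphic sectional curvature does not even give the comparison for $\lambda_1$ \cite{FWY}.
\end{remark}

We answer (b) in two cases. The first covers all indices and occurs in every odd dimension.

\begin{theorem}\label{thm:sasaki}
Let $S$ be a compact regular Sasakian manifold of dimension $2n+1\geq3$ with $\sec\geq1$. Then $\lambda_i(S)\geq\lambda_i(\Sp^{2n+1})$ for all $i\geq1$. If equality holds for some $i\geq1$, then $S$ has constant curvature $1$.
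\end{theorem}

In particular, the cone over $S$ carries at most as many independent homogeneous harmonic functions of degree $\leq d$ as $\R^{2n+2}$ does, for every real $d\geq0$. The second case assumes no special structure.

\begin{theorem}\label{thm:pinched}
For $n\geq2$ and $I\geq1$ there is $\varepsilon=\varepsilon(n,I)>0$ such that every closed $n$-manifold with $1\leq\sec_g\leq1+\varepsilon$ satisfies
\[
\lambda_i(M,g)\geq\lambda_i(\Sp^n),\qquad 1\leq i\leq I .
\]
\end{theorem}

\begin{remark}
The metrics on $S^3$ in \cite[Theorem~16.1]{LWX} have $\Ric\geq2$, violate the comparison at the fixed index $7714$, and converge smoothly to the round metric. Theorem~\ref{thm:pinched} shows that no such family exists with $\sec\geq1$, in any dimension or at any index. We do not settle Question~\ref{q:main}(b) in general, and our $\varepsilon$ depends on $I$.
\end{remark}

The scheme of comparing partner operators and counting a kernel is taken from \cite{LWX}. Their ladder of line bundles $(T^{1,0}S^2)^{\otimes k}$ does not carry over as it stands: on symmetric tensors in higher dimension, the Bochner formula has a curl term of the wrong sign. We use a different ladder. Its levels are finite dimensional, and the Laplacian appears at the top, as a limit, instead of at the bottom. Section~\ref{sec:abstract} contains the linear algebra.

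\begin{enumerate}
\item[Part 1.] Sections~\ref{sec:bundle}--\ref{sec:comparison} prove Theorem~\ref{thm:main}, in a form twisted by a line bundle. The $k$-th level is the space of holomorphic sections of $\operatorname{Sym}^k\E$, where $\E$ is the extension of the tangent bundle defined by the K\"ahler class. H\"ormander's $L^2$ estimate compares consecutive levels.

Several ingredients are known. The bundle $\E$ appears in \cite{Tian,GW}. The sections correspond to Shimura's nearly holomorphic functions; see \cite{Schwarz}. The positivity in Lemma~\ref{lem:BK} is of the type found by Demailly--Skoda \cite{DS} and Berndtsson \cite{Berndtsson}. The search for a monotone family of spectra was suggested by the work of Klartag and Putterman \cite{KP} on log-concave measures.

\item[Part 2.] Section~\ref{sec:sasaki} deduces Theorem~\ref{thm:sasaki} by Fourier decomposition along the Reeb circles. Section~\ref{sec:pinched}, which is independent of Part~1, proves Theorem~\ref{thm:pinched}. As in Gallot's work \cite{Gallot}, spherical harmonics are viewed as parallel tensors on the cone. We show that the curl terms are quadratic in the Jacobi operator of the cone, so that the linear curvature term absorbs them.
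\end{enumerate}

\section{The finite-dimensional ladder mechanism}\label{sec:abstract}

\begin{notation}\label{not:ladder}
Let $P_0,P_1,\ldots$ be Hilbert spaces of finite dimensions $d_0<d_1<\cdots$, and put $d_{-1}=0$. Let $T_k:P_{k-1}\to P_k$, $k\geq1$, be injective linear maps, and let $b_0,b_1,\ldots$ be positive numbers. On $P_k$ define
\[
A_k:=b_k\bigl(k+1-T_{k+1}^*T_{k+1}\bigr)\quad(k\geq0),\qquad
C_k:=b_{k-1}\bigl(k-T_kT_k^*\bigr)\quad(k\geq1),
\]
and set $\tau_k:=kb_{k-1}$ for $k\geq1$.
\end{notation}

\begin{prop}\label{prop:abstract}
Fix $k\geq1$ and assume $A_k\geq C_k$. Then:
\begin{enumerate}
\item $\lambda_i(A_k)\geq\lambda_i(A_{k-1})$ for $i<d_{k-1}$;
\item $\lambda_{d_{k-1}}(A_k)\geq\tau_k$;
\item if equality holds in \textup{(2)}, there is $0\neq F\in P_k$ with $T_k^*F=0$ and $\langle A_kF,F\rangle=\langle C_kF,F\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $C_kT_k=T_kA_{k-1}$, and $C_k=\tau_k$ on $\ker T_k^*=(T_kP_{k-1})^\perp$. Since $T_k$ is injective, all eigenvalues of $A_{k-1}$ are less than $\tau_k$. Thus the ordered spectrum of $C_k$ is that of $A_{k-1}$, followed by $d_k-d_{k-1}$ copies of $\tau_k$. Min--max gives (1) and (2).

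In case (3), $A_k\leq\tau_k$ on a subspace of dimension $d_{k-1}+1$. This subspace contains some $F\neq0$ in $\ker T_k^*$, which has codimension $d_{k-1}$. Then $\langle A_kF,F\rangle\leq\tau_k\|F\|^2=\langle C_kF,F\rangle\leq\langle A_kF,F\rangle$.
\end{proof}

\part{K\"ahler manifolds with bisectional curvature bounded below}

In this part $(M,g)$ is compact K\"ahler of complex dimension $n$ and satisfies \eqref{eq:BK}. By Siu--Yau \cite{SiuYau}, a compact K\"ahler manifold of positive bisectional curvature is biholomorphic to $\CP^n$; this applies to $M$.

\section{The extension bundle and its Bochner--Kodaira formula}\label{sec:bundle}

\begin{notation}\label{not:kahler}
Write $g=4\operatorname{Re}(h_{i\bar j}\,dz^i\otimes d\bar z^j)$ and $\omega=\sqrt{-1}\,h_{i\bar j}\,dz^i\wedge d\bar z^j$. Then $\Delta_g=h^{i\bar j}\partial_{z^i}\partial_{\bar z^j}$, and $g_{\FS}$ has potential $\log(1+|z|^2)$. All tensors are measured with $h$ and written in $h$-unitary frames $e_1,\ldots,e_n$ of $T^{1,0}M$. Repeated indices are summed from $1$ to $n$. With $[\nabla_i,\nabla_{\bar j}]e_p=R_{i\bar jp\bar q}e_q$, put
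\[
\tR_{i\bar jp\bar q}:=R_{i\bar jp\bar q}-\delta_{ij}\delta_{pq}-\delta_{iq}\delta_{pj}.
\]
Condition \eqref{eq:BK} says that $\tR(v,\bar v,w,\bar w)\geq0$ for all $v,w\in T^{1,0}M$.

Let $L=\mathcal O(m)$, $m\geq0$, carry a Hermitian metric whose curvature $\Theta_{i\bar j}=[\nabla_i,\nabla_{\bar j}]$ is at least $\mu\delta_{ij}$, for a constant $\mu\geq0$. Let $\Box=\db^*\db$ on sections of $L$, and set
\[
b_k:=k+n+1+\mu,\qquad d_k:=\tbinom{n+k}{n}\tbinom{n+k+m}{n}.
\]
For the trivial Hermitian bundle, $m=\mu=0$ and $\Box=-\Delta_g$.
\end{notation}

Let $\E$ be the smooth bundle $\C e_0\oplus T^{1,0}M$, and put $\E_k:=\operatorname{Sym}^k\E\otimes L$. Writing $x_a$ for $e_a$, we regard the elements of $\E_k$ as $L$-valued homogeneous polynomials of degree $k$ in $x_0,\ldots,x_n$. We use the fibre metric
\[
\langle u,v\rangle=\int_{\C^{n+1}}u(x)\overline{v(x)}\,d\gamma(x),\qquad d\gamma=\pi^{-n-1}e^{-|x|^2}dx .
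\]
Monomials are orthogonal, $|x^\beta|^2=\beta!$, and $\partial_a:=\partial/\partial x_a$ is the adjoint of multiplication by $x_a$. The operator
\[
\NN:=\sum_{j=1}^nx_j\partial_j
\]
satisfies $0\leq\NN\leq k$ and $\NN+x_0\partial_0=k$ on $\E_k$.

Let $\nabla$ be the connection on $\E_k$ induced by the Levi-Civita connection and the Chern connection of $L$, with $\nabla x_0=0$. Define a new unitary connection by
\begin{equation}\label{eq:D}
D_i:=\nabla_i+x_i\partial_0,\qquad D_{\bar j}:=\nabla_{\bar j}-x_0\partial_j .
\end{equation}
The added terms are $\nabla$-parallel, the operators $x_0\partial_j$ commute, and $\nabla$ is torsion free with curvature of type $(1,1)$. Hence the curvature of $D$ has no $(0,2)$-part. So $\db:=D^{0,1}$ is a holomorphic structure on $\E_k$, with Chern connection $D$. From $[x_i\partial_0,x_0\partial_j]=x_i\partial_j-\delta_{ij}x_0\partial_0$ we find that the curvature of $D$ is
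\begin{equation}\label{eq:curv}
R_{i\bar jp\bar q}\,x_q\partial_p+\Theta_{i\bar j}-x_i\partial_j+\delta_{ij}x_0\partial_0
=k\delta_{ij}+\Theta_{i\bar j}+\tR_{i\bar jp\bar q}\,x_q\partial_p .
\end{equation}
Let $P_k:=H^0(M,\E_k)$ with its $L^2$ inner product, and let $\Pi$ be the orthogonal projection onto $P_k$.

\begin{lemma}\label{lem:dim}
$\dim P_k=d_k$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:D} for $k=1$ and trivial $L$ exhibits $\E$ as a holomorphic extension $0\to\mathcal O\to\E\to T^{1,0}M\to0$. Its class is a nonzero multiple of $[\omega]\in H^1(M,\Omega^1)$, so it is nonzero. On $\CP^n$ this group is one dimensional and is spanned by the class of the Euler sequence. Therefore $\E\simeq\mathcal O(1)^{\oplus(n+1)}$. The holomorphic structure on $\E_k$ is the induced one, so $\E_k$ is a sum of $\binom{n+k}{n}$ copies of $\mathcal O(k+m)$.
\end{proof}

For an $\E_k$-valued $(0,1)$-form $\alpha$ with components $\alpha_j=\alpha(\bar e_j)$, define
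\[
Q(\alpha):=\int_{\C^{n+1}}\tR_{i\bar jp\bar q}\,\alpha_i(x)\,\overline{\alpha_j(x)}\;\bar x_p\,x_q\,d\gamma(x).
\]
The integrand is $\tR(v,\bar v,w,\bar w)$ with $v=\alpha_i(x)e_i$ and $w=\bar x_pe_p$. It is therefore nonnegative.

\begin{lemma}\label{lem:BK}
Every smooth $\db$-closed $\E_k$-valued $(0,1)$-form $\alpha$ satisfies
\[
\|\db^*\alpha\|^2\geq b_k\|\alpha\|^2+\sum_{i,j}\|D_{\bar i}\alpha_j\|^2+\int_MQ(\alpha).
\]
\end{lemma}

\begin{proof}
We have $\db^*\alpha=-D_i\alpha_i$ and $D_{\bar i}\alpha_j=D_{\bar j}\alpha_i$. Integrating by parts twice gives the Bochner--Kodaira formula
\[
\|\db^*\alpha\|^2=\sum_{i,j}\|D_{\bar i}\alpha_j\|^2
+\int_M\bigl\langle(\Omega_{i\bar j}+R_{i\bar jp\bar p})\alpha_i,\alpha_j\bigr\rangle ,
\]
where $\Omega_{i\bar j}$ is the curvature \eqref{eq:curv}. Since $R_{i\bar jp\bar p}=(n+1)\delta_{ij}+\tR_{i\bar jp\bar p}$ and $x_q\partial_p+\delta_{pq}=\partial_px_q$, the last integrand equals
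\[
(k+n+1)|\alpha|^2+\Theta_{i\bar j}\langle\alpha_i,\alpha_j\rangle+\tR_{i\bar jp\bar q}\langle x_q\alpha_i,x_p\alpha_j\rangle .
\]
The second term is at least $\mu|\alpha|^2$, and the third is $Q(\alpha)$.
\end{proof}

\begin{lemma}[H\"ormander's estimate]\label{lem:Horm}
For every smooth section $G$ of $\E_k$,
\[
b_k\|G-\Pi G\|^2\leq\|\db G\|^2 .
\]
If equality holds, then $\alpha=\db G$ satisfies $D_{\bar i}\alpha_j=0$ and $Q(\alpha)=0$ everywhere.
\end{lemma}

\begin{proof}
If $\db^*\db G=\lambda G$ with $\lambda>0$ and $G\neq0$, then $\alpha=\db G$ is nonzero and closed, and $\|\db^*\alpha\|^2=\lambda\|\alpha\|^2$. Lemma~\ref{lem:BK} gives $\lambda\geq b_k$. Now expand a general $G$ in eigensections. In the case of equality, $G-\Pi G$ lies in $\ker(\db^*\db-b_k)$. Then $\|\db^*\alpha\|^2=b_k\|\alpha\|^2$, and the other two terms in Lemma~\ref{lem:BK} vanish.
\end{proof}

\section{The ladder inequality and its limit}\label{sec:ladder}

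Multiplication by $x_0$ commutes with $D_{\bar j}$. It therefore defines injective maps
\[
T_k:P_{k-1}\longrightarrow P_k,\qquad T_kG=x_0G,\qquad\text{with }\ T_k^*F=\Pi\,\partial_0F .
\]
Let $A_k$, $C_k$ and $\tau_k=k(k+n+\mu)$ be as in Notation~\ref{not:ladder}. For $F\in P_k$ we have
\begin{equation}\label{eq:fock}
\|\partial_0F\|^2=k\|F\|^2-\langle\NN F,F\rangle,\qquad \|x_0F\|^2=\|F\|^2+\|\partial_0F\|^2 .
\end{equation}
Consequently
\begin{equation}\label{eq:A}
\langle A_kF,F\rangle=b_k\langle\NN F,F\rangle .
\end{equation}

\begin{prop}[Ladder inequality]\label{prop:ladder}
For every $k\geq1$ we have $A_k\geq C_k$. If $F\in P_k$ satisfies $\langle A_kF,F\rangle=\langle C_kF,F\rangle$, then the $\E_{k-1}$-valued form $\alpha$ with components $\alpha_j=\partial_jF$ satisfies $D_{\bar i}\alpha_j=0$ and $Q(\alpha)=0$.
\end{prop}

\begin{proof}
By \eqref{eq:D}, $[D_{\bar j},\partial_0]=\partial_j$. Since $F$ is holomorphic, this gives
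\[
\db(\partial_0F)=\alpha,\qquad\|\alpha\|^2=\sum_j\|\partial_jF\|^2=\langle\NN F,F\rangle .
\]
Apply Lemma~\ref{lem:Horm} to the section $\partial_0F$ of $\E_{k-1}$, and use \eqref{eq:fock}:
\begin{align*}
\langle C_kF,F\rangle
&=b_{k-1}\bigl(k\|F\|^2-\|\partial_0F\|^2\bigr)+b_{k-1}\|\partial_0F-\Pi\partial_0F\|^2\\
&\leq(b_{k-1}+1)\langle\NN F,F\rangle .
\end{align*}
As $b_{k-1}+1=b_k$, the right side is $\langle A_kF,F\rangle$. The equality case is that of Lemma~\ref{lem:Horm}.
\end{proof}

\begin{prop}\label{prop:limit}
For each fixed $i$, $\ \limsup_{k\to\infty}\lambda_i(A_k)\leq\lambda_i(\Box)$.
\end{prop}

\begin{proof}
Let $W$ be the span of the first $i+1$ eigensections of $\Box$. For $f\in W$ and $k\geq2$ put
\[
u_1=(\nabla_{\bar j}f)\,x_j,\qquad u_2=\tfrac12(\nabla_{\bar p}\nabla_{\bar q}f)\,x_px_q,\qquad
F=\frac{x_0^kf+x_0^{k-1}u_1+x_0^{k-2}u_2}{\sqrt{k!}} .
\]
All error terms below are uniform over $f\in W$ with $\|f\|=1$. Since $|x_0^a|^2=a!$,
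\[
\|F\|^2=1+O(k^{-1}),\qquad k\langle\NN F,F\rangle=\|\db f\|^2+O(k^{-1}).
\]
We have $\partial_ju_1=\nabla_{\bar j}f$. The tensor $\nabla_{\bar p}\nabla_{\bar q}f$ is symmetric, so also $\partial_ju_2=\nabla_{\bar j}u_1$. Hence
\[
D_{\bar j}F=(k!)^{-1/2}\,x_0^{k-2}\,\nabla_{\bar j}u_2,\qquad\|\db F\|^2=O(k^{-2}).
\]
By Lemma~\ref{lem:Horm}, $G=F-\Pi F$ satisfies $\|G\|^2=O(k^{-3})$. Since $0\leq\NN\leq k$, we get $k\langle\NN G,G\rangle=O(k^{-1})$. The triangle inequality for $\|\NN^{1/2}\cdot\|$, formula \eqref{eq:A} and $b_k/k=1+O(k^{-1})$ now give
\[
\|\Pi F\|^2=1+O(k^{-1}),\qquad\langle A_k\Pi F,\Pi F\rangle=\|\db f\|^2+O(k^{-1/2}).
\]
For large $k$ the linear map $f\mapsto\Pi F$ is thus injective on $W$. As $\|\db f\|^2\leq\lambda_i(\Box)$, min--max finishes the proof.
\end{proof}

\section{The comparison theorem and rigidity}\label{sec:comparison}

Let $\widetilde\rho$ be the Ricci form minus $(n+1)\omega$. It is a closed nonnegative $(1,1)$-form with components $\tR_{i\bar jp\bar p}$.

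\begin{lemma}\label{lem:rho}
If $\int_M\widetilde\rho^{\,n}=0$, then $(M,g)$ is holomorphically isometric to $(\CP^n,g_{\FS})$.
\end{lemma}

\begin{proof}
Since $H^2(M;\R)=\R[\omega]$, the class of $\widetilde\rho$ is zero. Hence $\int_M\widetilde\rho\wedge\omega^{n-1}=0$, and so $\widetilde\rho=0$. This means that $\sum_p\tR(v,\bar v,e_p,\bar e_p)=0$ for every $v$ and every unitary frame. All the terms are nonnegative, so they all vanish, and $\tR=0$. Thus the simply connected manifold $M$ has constant holomorphic sectional curvature $1$.
\end{proof}

\begin{theorem}\label{thm:twisted}
In the setting of Notation~\ref{not:kahler}, for every $k\geq1$,
\[
\lambda_i(\Box)\geq k(k+n+\mu)\qquad\text{whenever }\ i\geq d_{k-1}.
\]
If equality holds for one such pair $(k,i)$, then $(M,g)$ is holomorphically isometric to $(\CP^n,g_{\FS})$.
\end{theorem}

\begin{proof}
\textbf{Step (1)}. It suffices to treat $i=d_{k-1}$. Lemma~\ref{lem:dim} and Propositions~\ref{prop:abstract}, \ref{prop:ladder} and \ref{prop:limit} give
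\[
\tau_k\leq\lambda_i(A_k)\leq\lambda_i(A_{k+1})\leq\cdots\leq\lambda_i(\Box).
\]
This is the inequality.

\textbf{Step (2)}. Suppose that $\lambda_i(\Box)=\tau_k$. Then $\lambda_i(A_k)=\tau_k$. By Propositions~\ref{prop:abstract}(3) and \ref{prop:ladder}, there is $0\neq F\in P_k$ with $T_k^*F=0$ such that $\alpha_j=\partial_jF$ satisfies $D_{\bar p}\alpha_j=0$ and $Q(\alpha)=0$.

The form $\alpha$ is not identically zero. Otherwise $\NN F=0$ and $\partial_0F$ is holomorphic; then $\partial_0F=T_k^*F=0$, and $kF=(\NN+x_0\partial_0)F=0$. Hence $\sum_je_j\otimes\alpha_j$ is a nonzero holomorphic section of $T^{1,0}M\otimes\E_{k-1}$. It vanishes on no open set.

\textbf{Step (3)}. Write $F=\sum_{s=0}^kx_0^{k-s}u_s$, with $u_s$ homogeneous of degree $s$ in $x_1,\ldots,x_n$. The equation $D_{\bar j}F=0$ gives
\[
\partial_ju_{s+1}=\nabla_{\bar j}u_s,\qquad 0\leq s<k .
\]
If $u_1$ vanished on an open set, so would all $u_s$ with $s\geq1$, and so would $\alpha$. Therefore $v:=(\partial_ju_1)e_j$ is nonzero on a dense subset of $M$.

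The integrand of $Q(\alpha)$ is continuous and nonnegative, so it vanishes for all $x\in\C^{n+1}$. Divide it by $|x_0|^{2k-2}$ and let $x_0\to\infty$ with $x_1,\ldots,x_n$ fixed. This gives $\tR(v,\bar v,w,\bar w)=0$ for every $w$. Hence the nonnegative form $\widetilde\rho$ has a null vector at a dense set of points. So $\widetilde\rho^{\,n}\equiv0$, and Lemma~\ref{lem:rho} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L$ trivial in Theorem~\ref{thm:twisted}. Then $\Box=-\Delta_g$ and $d_k=\binom{n+k}{n}^2$, and $k(k+n)=\lambda_i(\CP^n,g_{\FS})$ for $d_{k-1}\leq i<d_k$.
\end{proof}

\part{Comparison with the round sphere}

\section{Regular Sasakian manifolds}\label{sec:sasaki}

We recall the structure of a compact regular Sasakian manifold $S$; see \cite{BG}. The unit Reeb field $\xi$ generates a free circle action whose orbits are geodesics, of length $2\pi\ell$ say. The quotient is a K\"ahler manifold $(M,g_B)$. The projection is a Riemannian submersion, and the contact form is a connection whose differential is twice the K\"ahler form of $g_B$. For $g:=4g_B$, this differential is the form $\omega$ of Notation~\ref{not:kahler}.

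\begin{proof}[Proof of Theorem~\ref{thm:sasaki}]
\textbf{Step (1)}. By O'Neill's formula, $g_B$-orthonormal vectors $X,Y$ satisfy
\[
\sec_{g_B}(X,Y)=\sec_S(X,Y)+3g_B(JX,Y)^2\geq1+3g_B(JX,Y)^2 .
\]
The right side is the sectional curvature of the complex space form of holomorphic sectional curvature $4$. For a K\"ahler curvature tensor, $R(X,JX,JY,Y)=R(X,Y,Y,X)+R(X,JY,JY,X)$. Applying this to the difference of the two curvature tensors, we see that $g$ satisfies \eqref{eq:BK}.

Let $H=c_1(\mathcal O(1))$ and write $[\omega]=2\pi aH$. Then $[\widetilde\rho]=2\pi(n+1)(1-a)H$, so $0<a\leq1$. By Lemma~\ref{lem:rho}, $a=1$ only for the Fubini--Study metric.

\textbf{Step (2)}. The circle bundle and its connection determine a Hermitian holomorphic line bundle $L_1$ with curvature form $\omega/\ell$. Thus $L_1=\mathcal O(p)$ with $p=a/\ell$ a positive integer. Decompose $L^2(S;\C)$ into Fourier modes $j\in\mathbb Z$ along the orbits. The modes $j$ and $-j$ are conjugate, hence isospectral. With a suitable choice of sign, the mode $j\geq0$ consists of the sections of $L_1^j$. For this bundle
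\[
m=jp,\qquad\Theta_{i\bar l}=\mu\delta_{il},\qquad\mu=j/\ell=m/a\geq m .
\]
The orbits are geodesics, so on this mode
\[
-\Delta_S=-2(\nabla_i\nabla_{\bar i}+\nabla_{\bar i}\nabla_i)+\mu^2=4\Box+2n\mu+\mu^2 .
\]
For $k\geq0$ and $d_{k-1}\leq i<d_k$, Theorem~\ref{thm:twisted} (or $\Box\geq0$, if $k=0$) shows that the $i$-th eigenvalue in the mode is at least
\begin{equation}\label{eq:mode}
(2k+\mu)(2k+\mu+2n)\geq(2k+m)(2k+m+2n).
\end{equation}

\textbf{Step (3)}. On $\Sp^{2n+1}\subset\C^{n+1}$, the Hopf mode $m\geq0$ is spanned by the harmonic polynomials of bidegree $(k+m,k)$, $k\geq0$. They have the eigenvalue on the right of \eqref{eq:mode}, with multiplicity $d_k-d_{k-1}$. So the mode $\pm j$ of $S$ dominates the mode $\pm jp$ of the sphere, index by index. This assigns injectively to each eigenvalue of $S$ an eigenvalue of $\Sp^{2n+1}$ that is not larger, and the comparison follows.

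Suppose that $g$ is not the Fubini--Study metric. Then every positive eigenvalue of $S$ is assigned a strictly smaller one: for $j\neq0$ because $\mu>m$, and for $j=0$ by Theorem~\ref{thm:main}. Hence $\lambda_i(S)>\lambda_i(\Sp^{2n+1})$ for all $i\geq1$. If instead $g=g_{\FS}$, then $S$ is the lens space $\Sp^{2n+1}/\mathbb Z_p$.
\end{proof}

\section{Pinched manifolds}\label{sec:pinched}

Now $n\geq2$ is the real dimension. Passing to the universal cover, which is compact, does not increase any eigenvalue. By Klingenberg's injectivity radius estimate and the Cheeger--Gromov theorem, closed simply connected $n$-manifolds with $1\leq\sec\leq1+\varepsilon_\nu$ and $\varepsilon_\nu\to0$ subconverge in $C^1$, after diffeomorphisms, to $\Sp^n$; see \cite[Chapters~6 and~11]{Petersen}. Each eigenvalue converges along such a sequence. Arguing by contradiction, we reduce Theorem~\ref{thm:pinched} to the following statement.

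\begin{prop}\label{prop:cluster}
Let $g_\nu$ be smooth metrics on $M=S^n$ that converge in $C^1$ to the unit round metric $g_0$, with $1\leq\sec_{g_\nu}\leq1+\varepsilon_\nu$ and $\varepsilon_\nu\to0$. Fix $k\geq1$ and put $\Lambda=k(k+n-1)$. For large $\nu$, the eigenvalues of $g_\nu$ that converge to $\Lambda$ are all at least $\Lambda$.
\end{prop}

\begin{notation}
We drop the index $\nu$, which is always large. Positive constants $c,C$ and the constants in $O(\cdot)$ depend only on $n$ and $k$.

Let $\widehat M=(0,\infty)\times M$ carry the cone metric $dr^2+r^2g$, with connection $\nabla$ and curvature $R$. The field $E=r\partial_r$ satisfies $\nabla E=\mathrm{Id}$ and $\iota_ER=0$. Let $\mathcal T=T\widehat M|_{r=1}=\R E\oplus TM$. The Jacobi operators $J_\zeta=R(\cdot,\zeta)\zeta$ satisfy
\begin{equation}\label{eq:J}
0\leq J_\zeta\leq\varepsilon\qquad\text{for unit }\zeta\in\mathcal T .
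\end{equation}
We identify a symmetric tensor $U$ with the polynomial $U(\zeta)=U(\zeta,\ldots,\zeta)$, write $\grad U$ for its gradient in $\zeta$, and put
\[
q(U):=\int_{|\zeta|=1}\langle J_\zeta\grad U(\zeta),\grad U(\zeta)\rangle\,d\zeta\geq0 .
\]

Let $V\to M$ be the bundle of trace-free symmetric $k$-tensors on $\mathcal T$, with the induced connection $D$. Its rank $\kappa$ is the multiplicity of $\Lambda$ on $\Sp^n$. For $g_0$, the bundles $\mathcal T=M\times\R^{n+1}$ and $V$ are trivial and flat. Identify $(TM,g)$ isometrically with $(TM,g_0)$ by the square root of $g_0^{-1}g$. Then the coefficients of $D$ converge uniformly to those of the flat connection.

Let $\mathcal V$ be the span of the first $\kappa$ eigensections of $D^*D$. By min--max their eigenvalues tend to zero. Hence, uniformly for $F\in\mathcal V$,
\begin{equation}\label{eq:small}
\|DF\|\leq o(1)\|F\|,\qquad\|D^*DF\|\leq o(1)\|DF\| .
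\end{equation}
\end{notation}

The hypothesis controls only Jacobi operators. The first lemma shows that this is enough to control $DF$.

\begin{lemma}\label{lem:elliptic}
For $F\in\mathcal V$ we have $\|DF\|^2\leq C\varepsilon\int_Mq(F)$.
\end{lemma}

\begin{proof}
\textbf{Step (1)}. For a $V$-valued form $\beta$ and $\zeta\in\mathcal T$, let $\beta^\zeta$ be the scalar form obtained by evaluating the polynomial values at $\zeta$. Let $\zeta^\top$ be the $TM$-component of $\zeta$. On $V$-valued one-forms consider the first-order operator
\[
\mathcal A\beta:=\bigl(D^*\beta,\ \zeta\mapsto\iota_{\zeta^\top}(d^D\beta)^\zeta\bigr).
\]
Its second component is a $T^*M$-valued homogeneous polynomial of degree $k+1$, which we measure in $L^2$ of the unit sphere of $\mathcal T$. We claim that
\begin{equation}\label{eq:coercive}
\|\beta\|_{H^1}\leq C\|\mathcal A\beta\|_{L^2}.
\end{equation}
The coefficients of $\mathcal A$ converge uniformly, so it suffices to prove this for $g_0$. For that it suffices to show that $\mathcal A$ has injective symbol and trivial kernel.

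If the symbol at a covector $\theta\neq0$ annihilates $\beta$, then for all $\zeta$,
\[
\langle\theta,\beta^\zeta\rangle=0,\qquad\theta(\zeta^\top)\beta^\zeta-\beta^\zeta(\zeta^\top)\theta=0 .
\]
Pairing the second equation with $\beta^\zeta$ gives $\theta(\zeta^\top)|\beta^\zeta|^2=0$. Hence $\beta=0$.

Next let $\mathcal A\beta=0$. Then $\beta$ is smooth. Fix a constant vector $0\neq\zeta\in\R^{n+1}$, and let $\Omega$ be the radial pullback of $d\beta^\zeta$ to $\R^{n+1}\setminus\{0\}$. Then $d\Omega=0$ and $\iota_\zeta\Omega=0$, so the Lie derivative of $\Omega$ along $\zeta$ vanishes. Thus the coefficients of $\Omega$ are constant on the lines parallel to $\zeta$ that miss the origin. They are also homogeneous of degree $-2$, so $\Omega=0$. Therefore $\beta^\zeta$ is closed and coclosed on $\Sp^n$, and it vanishes because $n\geq2$. This proves \eqref{eq:coercive}.

\textbf{Step (2)}. Take $\beta=DF$. Then $d^D\beta$ is the curvature $R$ acting on $F$. For $w\in TM$,
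\[
(d^D\beta)^\zeta(\zeta^\top,w)=-\langle R(\zeta,w)\zeta,\grad F(\zeta)\rangle=\langle w,J_\zeta\grad F(\zeta)\rangle .
\]
By \eqref{eq:J}, $J_\zeta^2\leq\varepsilon J_\zeta$ for unit $\zeta$. So \eqref{eq:coercive} yields
\[
\|DF\|^2\leq C\|D^*DF\|^2+C\varepsilon\int_Mq(F).
\]
The first term on the right is absorbed by \eqref{eq:small}.
\end{proof}

For functions on $M$ put $B(f,\phi):=\int_M(\langle\nabla f,\nabla\phi\rangle-\Lambda f\phi)$.

\begin{lemma}\label{lem:realladder}
Let $F\in\mathcal V$, $f:=F(E)/k!$ and $\eta:=\|DF\|$. Then
\begin{align}
B(f,f)&\geq c\int_Mq(F)-C\eta^2,\label{eq:B1}\\
|B(f,\phi)|&\leq C\eta\|\phi\|_{H^1}\qquad(\phi\in H^1(M)),\label{eq:B2}\\
\|F\|&\leq C\|f\| .\label{eq:B3}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step (1)}. Extend $F$ to the cone by radial parallel transport, so that $|\nabla F|=r^{-1}|DF|$. Norms and adjoints of tensors on the cone refer to the measure $d\sigma=e^{-r^2/2}dV$. Thus $\nabla^*U=-\operatorname{div}U+\iota_EU$. Since $n\geq2$, all integrals below converge, and integration by parts leaves no term at the vertex.

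Define trace-free symmetric $s$-tensors
\[
U_s:=\frac{\iota_E^{k-s}F}{(k-s)!}\quad(0\leq s\leq k),\qquad U_{k+1}:=0 .
\]
Then $U_0=r^kf$ and $U_k=F$. Using $\nabla E=\mathrm{Id}$ and the vanishing of traces, we get
\begin{equation}\label{eq:errors}
\nabla U_s=U_{s+1}+Y_s\quad(s\leq k),\qquad\nabla^*U_{s+1}=(k-s)U_s+Z_s\quad(s<k),
\end{equation}
where $Y_s$ and $Z_s$ are contractions of $\nabla F$ and copies of $E$. In particular $\|Y_s\|,\|Z_s\|\leq C\eta$.

\textbf{Step (2)}. Let $U$ be one of the tensors $U_s$ with $s\geq1$. Commuting derivatives, and using $\nabla^2(r^2/2)=\mathrm{Id}$, gives
\begin{equation}\label{eq:bochner}
\|\nabla^*U\|^2=\|\nabla U\|^2-\tfrac12\|\nabla_aU_{b\cdots}-\nabla_bU_{a\cdots}\|^2+\|U\|^2+\int\mathcal K(U)\,d\sigma .
\end{equation}
Here, with the convention that $R_{abab}$ is a sectional curvature,
\[
\mathcal K(U)=\Ric_{ab}U_{a\cdots}U_{b\cdots}-(s-1)R_{acbd}U_{ab\cdots}U_{cd\cdots}.
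\]
For trace-free $U$ one has $\mathcal K(U)=c_s\,q(U)$ with $c_s>0$; see \cite{BM}. Indeed, by homogeneity $q(U)$ is a positive multiple of the mean of $R_{acbd}\,\zeta_a\zeta_b\,\partial_cU\,\partial_dU$ for the standard Gaussian in $\zeta$. The derivatives of $U$ are harmonic polynomials, and Gaussian integration by parts shows that this mean is $s\cdot s!\,\mathcal K(U)$.

Since $U_{s+1}$ is symmetric, \eqref{eq:errors} shows that the curl term in \eqref{eq:bochner} is $O(\eta^2)$.

\textbf{Step (3)}. Put $\Gamma_s:=\|\nabla U_s\|^2-(k-s)\|U_s\|^2$. For $s<k$, expand $\|Y_s\|^2$ and $\|Z_s\|^2$. The cross terms cancel in $(k-s)\|Y_s\|^2-\|Z_s\|^2$, because
\begin{equation}\label{eq:adj}
\langle\nabla U_s,U_{s+1}\rangle=\langle U_s,\nabla^*U_{s+1}\rangle .
\end{equation}
Together with Step (2), this gives
\begin{align*}
(k-s)\Gamma_s&=\|\nabla^*U_{s+1}\|^2-(k-s)\|U_{s+1}\|^2+(k-s)\|Y_s\|^2-\|Z_s\|^2\\
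&=\Gamma_{s+1}+c_{s+1}\int q(U_{s+1})\,d\sigma+O(\eta^2).
\end{align*}
Now $\Gamma_k\geq0$, every $q(U_s)$ is nonnegative, and $\int q(U_k)\,d\sigma$ is a fixed positive multiple of $\int_Mq(F)$. Iterating,
\[
\Gamma_0\geq c\int_Mq(F)-C\eta^2 .
\]

\textbf{Step (4)}. For $\Phi=r^k\phi$, integration in $r$ gives
\[
\langle\nabla U_0,\nabla\Phi\rangle-k\langle U_0,\Phi\rangle=B(f,\phi)\int_0^\infty r^{2k+n-2}e^{-r^2/2}\,dr .
\]
Taking $\phi=f$ proves \eqref{eq:B1}. By \eqref{eq:errors}, the left side equals $\langle Y_0,\nabla\Phi\rangle+\langle Z_0,\Phi\rangle$, which proves \eqref{eq:B2}.

Finally, \eqref{eq:errors} and \eqref{eq:adj} give $\|U_{s+1}\|^2=(k-s)\|U_s\|^2+O(\eta\|F\|)$. Hence $\|F\|^2\leq C\|f\|^2+C\eta\|F\|$, and \eqref{eq:B3} follows from \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
Let $\mathcal W$ be the $\kappa$-dimensional span of the eigenfunctions whose eigenvalues converge to $\Lambda$. Every other eigenvalue $\lambda$ satisfies $|\lambda-\Lambda|\geq c(1+\lambda)$. For $F\in\mathcal V$, write $f=f'+f''$ with $f'\in\mathcal W$ and $f''\perp\mathcal W$. Testing \eqref{eq:B2} with $\phi=\operatorname{sgn}(-\Delta_g-\Lambda)f''$ gives
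\[
\|f''\|_{H^1}\leq C\eta .
\]
With \eqref{eq:B3} and \eqref{eq:small}, this implies $\|F\|\leq C\|f'\|$. So $F\mapsto f'$ is injective, and it maps $\mathcal V$ onto $\mathcal W$ because the dimensions agree. By \eqref{eq:B1} and Lemma~\ref{lem:elliptic},
\[
B(f',f')=B(f,f)-B(f'',f'')\geq c\int_Mq(F)-C\eta^2\geq(c-C\varepsilon)\int_Mq(F)\geq0 .
\]
Thus $B$ is nonnegative on $\mathcal W$. This proves the proposition, and with it Theorem~\ref{thm:pinched}.
\end{proof}

\end{document}
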